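# Approximate probabilistic query evaluation at the cost of Boolean evaluation

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the time complexity of *approximate probabilistic query evaluation*. The input is a database of $N$ uncertain facts, and the task is to estimate the probability of a Boolean query within a factor $1\pm\epsilon$. For probabilities with $O(\log N)$ bits, we prove that every self-join-free conjunctive query can be approximated in the time needed to evaluate it on an ordinary database, up to a factor $\tilde O(\epsilon^{-2})$. In particular, every acyclic self-join-free query has an $\tilde O(N/\epsilon^2)$-time approximation scheme.

For an arbitrary union of conjunctive queries, we identify a finite set of derived queries, its *generic supports*, and prove that approximation is as hard as evaluating the hardest of them, up to polylogarithmic factors in both directions. The same objects give a parameterized dichotomy. Unless W[1] has randomized fixed-parameter algorithms, a recursively enumerable class of queries of bounded arity has a fixed-parameter approximation scheme if and only if its generic supports have bounded treewidth. The main tool is an importance sampler that runs a knockout tournament among pairwise independent possible worlds.

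## 1 Introduction

Probabilistic query evaluation (PQE) is the task of computing the probability that a query holds in a database whose facts are present at random. It is the basic problem of probabilistic databases, and it is #P-hard already for the query $R(x)\wedge S(x,y)\wedge T(y)$ [11]. One therefore asks for an approximation. Query probabilities are often tiny, so the error should be relative.

The classical solution lists all matches of the query and applies the Karp–Luby estimator to the resulting DNF formula [17, 20]. This takes polynomial time for a fixed query, but the list can be far longer than the time needed to decide whether a match exists. A path query with $k$ atoms can have $N^{\Omega(k)}$ matches [6] and is decided in near-linear time [24]. Direct sampling avoids the list, but needs about $1/P$ samples when the answer is $P$. Methods based on automata and circuits avoid both difficulties for self-join-free queries of bounded hypertree width [9], at the price of a polynomial overhead. This leaves a basic question: *for which queries can the probability be approximated as fast as the query can be evaluated, and what is the cost for the others?*

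**Our contribution.** We answer this question for all Boolean unions of conjunctive queries (UCQs) without constants. To a query $Q$ we associate a finite, computable set $\mathcal G(Q)$ of conjunctive queries, called its generic supports. For probabilities with $O(\log N)$ bits and every $\alpha\ge1$, we prove (Theorems 3.1 and 4.1):

> The probability of $Q$ can be approximated in time $\tilde O(N^\alpha/\epsilon^2)$ if and only if every query in $\mathcal G(Q)$ can be evaluated in randomized time $\tilde O(N^\alpha)$.

The equivalence is unconditional. It holds for tuple-independent and for block-independent databases.

If $Q$ is a self-join-free conjunctive query, then $\mathcal G(Q)=\{Q\}$, so every evaluation algorithm transfers. We obtain time $\tilde O(N/\epsilon^2)$ for acyclic queries [24], $\tilde O(N^{1.41}/\epsilon^2)$ for the triangle query [3], and $\tilde O(N^{w}/\epsilon^2)$ for queries of submodular width $w$ [1].

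Self-joins can raise the cost. For example, approximating the probability of a directed walk with four edges is at least as hard as detecting a triangle. For classes of bounded arity, we show that the treewidth of the generic supports decides whether a fixed-parameter approximation scheme exists (Theorem 4.4). The problem is W[1]-hard even for queries of treewidth one (Corollary 4.5).

**Related work.** Dalvi and Suciu [11] classified exact PQE for UCQs. Van Bremen and Meel [9], building on [5], gave an approximation scheme for self-join-free queries of bounded hypertree width that is polynomial in both the query and the database. Related schemes are known for two-terminal reliability [15] and for DNNF circuits [21]. Vatsa and Eiers [22] recently reduced the cost for a smooth circuit $\varphi$ on $n$ variables to $O(n|\varphi|^2\epsilon^{-2})$ operations, a bound that is at least cubic in the number of relevant facts. We know of no earlier near-linear scheme that covers all acyclic self-join-free queries.

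Feng, Glavic, Huber, Kennedy and Rudra [14] asked our question for expected multiplicities under bag semantics, and matched the cost of deterministic query plans there. They note that the known methods for set semantics, which is our setting, are much slower. Amarilli, van Bremen, Gaspard and Meel [4] contrast the running time $N^{O(|Q|)}$ of Karp–Luby with bounds such as $2^{|Q|}\mathrm{poly}(N)$. Assuming $\mathrm{RP}\ne\mathrm{NP}$, they rule out time $\mathrm{poly}(|Q|,N)$ for treewidth-one queries with self-joins. Theorem 4.4 determines when a fixed-parameter bound is possible.

Dell, Lapinskas and Meeks [12, 13] reduce approximate *counting* of size-$k$ witnesses to colourful decision with overhead $\log^{O(k)}N$, and Focke et al. [16] apply this to query answers. We use the same kind of oracle. Counting does not solve our problem, because the expected number of surviving matches can exceed the probability that one survives by a polynomial factor. Bienvenu, Figueira and Lafourcade [8] study minimal supports of queries and show that counting them is #P-hard for acyclic queries with self-joins. Our classification by the hardest member of a family of quotients resembles that of Curticapean, Dell and Marx [10] for exact subgraph counting.

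## 2 Preliminary

**Databases and queries.** A *fact* has the form $R(c_1,\dots,c_r)$ with $r\ge1$. A *database* is a finite set of facts, and its domain is the set of elements that occur in them. A *homomorphism* $D\to D'$ is a map between the domains that sends facts to facts. A database is a *core* if each of its endomorphisms is an automorphism.

We identify a Boolean conjunctive query $M$ with its nonempty set of atoms, viewed as a database. Thus $D\models M$ if there is a homomorphism $M\to D$. We write $\mathrm{Eval}(M)$ for the problem of deciding this. The query is *self-join-free* if no relation symbol occurs twice. A UCQ is a disjunction $Q=Q_1\vee\dots\vee Q_q$ of conjunctive queries, and $k$ denotes the largest number of atoms in a disjunct.

**Probabilistic databases.** A *block distribution* $\mu$ on a finite set $V$ is given by a partition of $V$ into blocks and probabilities $p(v)$ that sum to at most one in each block. In a random *world* $W\sim\mu$, each block independently contributes at most one element, namely $v$ with probability $p(v)$. A *block-independent database* is a database of $N$ facts with a block distribution. It is *tuple-independent* if all blocks are singletons.

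The *precision* is $b\ge1$ if every $p(v)$ is a multiple of $2^{-b}$. We put $P=\Pr[W\models Q]$. An *$\epsilon$-approximation* is a number that lies in $[(1-\epsilon)P,(1+\epsilon)P]$ with probability at least $2/3$.

Other probabilities can be rounded down to precision $\log_2(k/(\epsilon p_{\min}))+O(1)$, where $p_{\min}$ is the least positive probability. This amounts to deleting each fact of $W$ with probability at most $\epsilon/k$. Since $k$ facts suffice to satisfy $Q$, the value $P$ decreases by at most $\epsilon P$.

We use a word RAM that can draw uniform integers from a given range. The notation $O_Q$ hides a computable function of $Q$, and $\tilde O$ also hides powers of $\log(N/\epsilon)$ whose exponent may depend on $Q$. An FPTRAS is an $\epsilon$-approximation algorithm with running time $g(|Q|)\cdot\mathrm{poly}(\text{input length},1/\epsilon)$ for a computable $g$.

**Generic supports.** A *support* of $Q$ is a database that satisfies $Q$. It is *minimal* if no proper subset is a support. Homomorphic images of supports are supports.

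**Definition 2.1 (Generic support).** A *folding* is a homomorphism that is a bijection on facts. A minimal support $M$ is *generic* if every folding from a support onto $M$ is an isomorphism. We write $\mathcal G(Q)$ for the set of generic supports, up to isomorphism.

**Lemma 2.2.** *For every UCQ $Q$:*

1. *$W\models Q$ if and only if some $M\in\mathcal G(Q)$ has a homomorphism to $W$ that is injective on facts.*
2. *Every generic support is a core with at most $k$ facts. The set $\mathcal G(Q)$ is computable and has at most $qk^k$ members.*
3. *If $Q$ is a self-join-free conjunctive query, then $\mathcal G(Q)=\{Q\}$.*

## 3 Approximation by Boolean evaluation

We show that algorithms for the generic supports can be used as black boxes.

**Theorem 3.1.** *Let $Q$ be a UCQ. Suppose that, for every $M\in\mathcal G(Q)$, the problem $\mathrm{Eval}(M)$ can be solved with bounded error in time $T(N)\ge N$ on databases with at most $N$ facts. Then, on block-independent databases of precision $b$, an $\epsilon$-approximation of $P$ can be computed in time*
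$$O_Q\big(\epsilon^{-2}\log(2/\epsilon)\cdot b^{O(k)}\cdot T(N)\big).$$

**Technique overview.** Suppose first that each atom draws its facts from a separate, independent part of the database. Let $f(X)$ be the probability of a match when the first part is fixed to $X$ and the others are random. We want the mean $m$ of $f$. The difficulty is that $m$ may come from rare worlds on which $f$ is much larger than $m$.

The function $f$ is monotone and subadditive. Hence the union of $2^j$ ordinary worlds has expected value at most $2^jm$, and a single world of value well above $2^jm$ stands out against that union. We place many worlds at the leaves of a binary tree and compare sibling subtrees by the values of their unions. A world $W$ typically survives at least about $\log(f(W)/m)$ rounds. Selecting the winner of a random subtree therefore favours valuable worlds as importance sampling requires.

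The selection probability depends only on the number of rounds won. We can compute it exactly, so wrong comparisons cause no bias. The analysis needs only pairwise independence, which lets us represent the tree implicitly.

We then treat the parts one at a time, and the sampler for the later parts supplies the comparisons for the earlier ones. Finally, colour coding [2] creates independent parts. With self-joins, several atoms may use the same fact, and generic supports account for the ways in which this can happen. Proofs omitted below appear in the appendix.

### 3.1 The tournament sampler

Let $\mu$ be a block distribution of precision $b$ on $V$, and let $J\ge1$ be an integer. Let $f:2^V\to[0,1]$ be monotone and subadditive, the latter meaning $f(X\cup Y)\le f(X)+f(Y)$. A *scorer* for $f$ is a randomized procedure that, on any input $U$, returns a number in $[f(U)/2,\,2f(U)]$ with probability at least $1-2^{-J}$. Put
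$$m=\mathbb E_\mu f,\qquad K=5(J+1)^2.$$

**Lemma 3.2.** *Suppose that $m=0$ or $m\ge2^{-J}$. Algorithm 1 makes at most $2J$ calls to the scorer and takes $(|V|+1)\,\mathrm{poly}(J,b)$ further time. It returns a world $W$ in the support of $\mu$ and a weight $\omega>0$ such that*
$$\mathbb E[\omega\,g(W)]=\mathbb E_\mu g\ \text{ for every function }g,\qquad \mathbb E[\omega^2f(W)^2]\le Km^2.$$

**The worlds.** Identify $\mathbb F_2^b$ with $\{0,\dots,2^b-1\}$ by binary expansion. In each block $B$, assign disjoint intervals $I_v$ of length $2^bp(v)$ to the elements $v\in B$. Draw $A_B\in\mathbb F_2^{b\times J}$ and $c_B\in\mathbb F_2^b$ uniformly and independently. For $x\in\mathbb F_2^J$, define
$$W_x=\bigcup_B\{v\in B: A_Bx+c_B\in I_v\}.$$
Regard the strings $x$ as the leaves of the complete binary tree of height $J$, whose nodes are prefixes. For a node $u$, let $U_u$ be the union of the worlds at the leaves below $u$. The next lemma is a standard property of affine hashing; compare [7].

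**Lemma 3.3.** *The worlds $W_x$ have distribution $\mu$ and are pairwise independent. Each set $U_u$ can be computed in time $(|V|+1)\,\mathrm{poly}(J,b)$.*

**The tournament.** The *score* of a non-root node $u$ is the result of an independent call to the scorer on $U_u$. It is computed when first needed and then stored. The *favourite* child of a node is the child with the larger score, with ties going to the left. For a leaf $x$, let $h(x)\in\{0,\dots,J\}$ be the largest $j$ such that the ancestors of $x$ at heights $0,\dots,j-1$ are all favourite children.

> **Algorithm 1: Tournament**
> 1. Draw the maps $(A_B,c_B)$.
> 2. Choose $j\in\{0,\dots,J\}$ uniformly, and then a uniform node of height $j$.
> 3. From this node, follow favourite children down to a leaf $x$.
> 4. Compute $h(x)$ by walking from $x$ towards the root.
> 5. Return $W_x$ and the weight $\omega(x)=(J+1)/(2^{h(x)+1}-1)$.

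The weight combines the $J+1$ ways of reaching a leaf, as in the balance heuristic of Veach and Guibas [23].

### 3.2 Sampling several independent parts

Let $V_1,\dots,V_k$ be disjoint sets of total size at most $N$, with independent block distributions $\mu_1,\dots,\mu_k$ of precision $b$. An unknown relation $H\subseteq V_1\times\dots\times V_k$ is accessed through the oracle
$$F(X_1,\dots,X_k)=\mathbf 1\big[H\cap(X_1\times\dots\times X_k)\ne\emptyset\big].$$
Write $\mu$ for the product distribution and $\pi=\mathbb E_\mu F$. From now on $J=kb$.

**Lemma 3.4.** *With $(2kb)^{O(k)}$ oracle calls and $N(2kb)^{O(k)}$ further time, Algorithm 3 returns a world $W=(W_1,\dots,W_k)$ in the support of $\mu$ and a weight $\omega>0$ such that*
$$\mathbb E[\omega\,g(W)]=\mathbb E_\mu g\ \text{ for every function }g,\qquad \mathbb E[\omega^2F(W)]\le K^k\pi^2.$$

For arbitrary sets $X_j\subseteq V_j$, define
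$$f_i(X_1,\dots,X_i)=\mathbb E\,F(X_1,\dots,X_i,W_{i+1},\dots,W_k),$$
where the $W_j\sim\mu_j$ are independent. Thus $f_0=\pi$ and $f_k=F$.

Fix $X=(X_1,\dots,X_i)$. The function $f_{i+1}(X,\cdot)$ is monotone and subadditive, since $F$ has these properties in each argument. Its mean is $f_i(X)$. If this mean is positive, then some tuple of $H$ has its first $i$ entries in $X_1,\dots,X_i$ and its other entries of positive probability. Hence
$$f_i(X)=0\quad\text{or}\quad f_i(X)\ge2^{-J}. \tag{1}$$
To apply Lemma 3.2, it remains to build a scorer. Set
$$\eta=\frac1{2k},\qquad s=32k^2K,\qquad \gamma=\min\Big\{2^{-J},\frac1{8s}\Big\},$$
and let $d$ be the least odd integer that is at least $8\ln(1/\gamma)$.

> **Algorithm 2: Estimate$_i(X)$**
> 1. If $i=k$, return $F(X)$.
> 2. In one *trial*, obtain $(W,\omega)$ from Tournament on $\mu_{i+1}$ with scorer Estimate$_{i+1}(X,\cdot)$. Make a fresh call $z\leftarrow$ Estimate$_{i+1}(X,W)$ and record $\omega z$.
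> 3. Return the median of $d$ averages, each over $s$ trials. All trials are independent.

> **Algorithm 3: Sample**
> 1. For $i=1,\dots,k$, obtain $(W_i,\omega_i)$ from Tournament on $\mu_i$ with scorer Estimate$_i(W_1,\dots,W_{i-1},\cdot)$.
> 2. Return $(W_1,\dots,W_k)$ and $\omega=\omega_1\cdots\omega_k$.

**Lemma 3.5.** *For all $i$ and $X$, with probability at least $1-\gamma$,*
$$(1-\eta)^{k-i}f_i(X)\le \mathrm{Estimate}_i(X)\le(1+\eta)^{k-i}f_i(X).$$

Since $(1-\eta)^k\ge1/2$ and $(1+\eta)^k\le2$, these procedures are valid scorers.

### 3.3 Reducing a query to independent parts

Let $D$ be the input database and $\mu$ its block distribution. A *test* $\tau=(M,\chi)$ consists of a generic support $M$ and a colouring $\chi$ of the blocks by the facts of $M$. In a random test, $M$ is uniform in $\mathcal G(Q)$ and the colours are uniform and independent.

For $a\in M$, let $V_a$ be the union of the blocks of colour $a$. These parts are independent under $\mu$. Let $F_\tau$ be the oracle of the relation
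$$H_\tau=\{(\phi(a))_{a\in M}:\ \phi:M\to D\text{ is a homomorphism and }\phi(a)\in V_a\text{ for all }a\}.$$
For a world $W$, write $F_\tau(W)$ for its value on $(W\cap V_a)_{a\in M}$. Put
$$r(W)=\Pr_\tau[F_\tau(W)=1],\qquad \rho=\frac1{|\mathcal G(Q)|\,k^k}.$$

**Lemma 3.6.** *Each call to $F_\tau$ reduces in time $O_Q(N)$ to $\mathrm{Eval}(M)$ on at most $N$ facts. For every world $W$, we have $r(W)\ge\rho$ if $W\models Q$, and $r(W)=0$ otherwise.*

*Proof of Theorem 3.1.* Draw a random test $\tau$ and apply Lemma 3.4 to its $|M|\le k$ parts, obtaining $(W,\omega)$. If $F_\tau(W)=0$, set $Y=0$. Otherwise draw fresh tests until one accepts $W$, let $G$ be the number drawn, and set $Y=\omega G$. This is the multiplicity correction of [20].

Given an accepted $W$, the variable $G$ is geometric, with mean $1/r(W)$ and second moment at most $2/\rho^2$. Reading $0/0$ as $0$, Lemmas 3.4 and 3.6 give
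$$\mathbb E\,Y=\mathbb E_\tau\,\mathbb E_{W\sim\mu}\frac{F_\tau(W)}{r(W)}=\Pr_\mu[r(W)>0]=P.$$
Also $\pi_\tau:=\mathbb E_\mu F_\tau\le P$, so
$$\mathbb E\,Y^2\le2\rho^{-2}K^k\,\mathbb E_\tau[\pi_\tau^2]\le2\rho^{-2}K^kP^2.$$
Return the average of $t=\lceil20\rho^{-2}K^k\epsilon^{-2}\rceil$ independent copies of $Y$. By Chebyshev's inequality, its error exceeds $\epsilon P$ with probability at most $1/10$.

The expected number of fresh tests is at most $t/\rho$. We abort if it exceeds $10t/\rho$, which happens with probability at most $1/10$. The algorithm then makes at most $C=O_Q(\epsilon^{-2}b^{O(k)})$ oracle calls. We answer each by a majority of $O(\log C)$ runs of the evaluation algorithm, so that all answers are correct except with probability $1/10$. The total failure probability is below $1/3$, and the time bound follows. ∎

## 4 Matching lower bounds

Every generic support contributes to the cost, even if all facts are independent and equally likely.

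**Theorem 4.1.** *Let $M\in\mathcal G(Q)$. Given a database $D$ with $N\ge2$ facts, one can construct in time $O_Q(N)$ a tuple-independent database on which a $\frac12$-approximation of the probability of $Q$ decides whether $D\models M$. It has at most $kN$ facts, all of probability $2^{-b}$ with $b=O(k\log(kN))$.*

*Proof.* Let $\ell=|M|$ and $n=\ell N$. Take the product
$$D'=\{R((x_1,c_1),\dots,(x_r,c_r)):\ R(x_1,\dots,x_r)\in M,\ R(c_1,\dots,c_r)\in D\}.$$
It has at most $n$ facts, and both coordinate projections are homomorphisms. Give every fact probability $p=2^{-b}$, where $b=\lceil\log_2(4n^{\ell+1})\rceil$.

**Completeness.** If $\phi:M\to D$ is a homomorphism, then $x\mapsto(x,\phi(x))$ embeds $M$ in $D'$. Hence $P\ge p^\ell$.

**Soundness.** Suppose that $D\not\models M$, and let $S\subseteq D'$ be a support of $Q$. Its first projection is a support contained in $M$, so by minimality it is all of $M$. Thus $|S|\ge\ell$. If $|S|=\ell$, this projection is a folding, and hence an isomorphism. Its inverse followed by the second projection would map $M$ to $D$, a contradiction. So every support in $D'$ has at least $\ell+1$ facts, and
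$$P\le(np)^{\ell+1}\le p^\ell/4.$$

A correct estimate is at least $p^\ell/2$ in the first case and at most $3p^\ell/8$ in the second. ∎

Theorems 3.1 and 4.1 together prove the equivalence stated in the introduction.

For an example, take $Q=E(x_0,x_1)\wedge E(x_1,x_2)\wedge E(x_2,x_3)\wedge E(x_3,x_4)$. The directed triangle is a minimal support. Any support with three facts contains a directed cycle. If the support maps to the triangle, the length of that cycle is divisible by three, so the support is itself a triangle. The triangle is therefore generic, and approximating $Q$ is at least as hard as detecting triangles.

We turn to classes of queries. We use two published results.

**Theorem 4.2 (Grohe [18]).** *Let $\mathcal C$ be a recursively enumerable class of cores of bounded arity and unbounded treewidth. Deciding $D\models M$ for $M\in\mathcal C$, with parameter $|M|$, is W[1]-hard.*

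**Theorem 4.3 (van Bremen and Meel [9]).** *For self-join-free conjunctive queries of bounded hypertree width, PQE on tuple-independent databases with rational probabilities has an $\epsilon$-approximation algorithm that is polynomial in the query length, the database length and $1/\epsilon$.*

The following dichotomy needs no restriction on the precision.

**Theorem 4.4.** *Let $\mathcal Q$ be a recursively enumerable class of UCQs of bounded arity. If $\bigcup_{Q\in\mathcal Q}\mathcal G(Q)$ has bounded treewidth, then PQE for $\mathcal Q$ on tuple-independent databases has an FPTRAS. Otherwise it has none, unless every problem in W[1] has a bounded-error randomized fixed-parameter algorithm.*

**Corollary 4.5.** *Approximate PQE, parameterized by the query, is W[1]-hard for acyclic conjunctive queries of treewidth one and arity two.*

*Proof.* For $\ell\ge2$, consider
$$Q^{(\ell)}=\bigwedge_{1\le i<j\le\ell}R_i(x_{ij})\wedge E_{ij}(x_{ij},y_{ij})\wedge R_j(y_{ij}).$$
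Its underlying graph is a matching. The database $M_\ell=\{R_i(z_i):i\le\ell\}\cup\{E_{ij}(z_i,z_j):i<j\}$ is a support. It is minimal because it has one fact for each symbol.

A support that folds onto $M_\ell$ also has one fact for each symbol. The query forces its $E_{ij}$-fact to join the elements of its $R_i$-fact and its $R_j$-fact. It therefore has at most $\ell$ elements, and the folding is an isomorphism. So $M_\ell$ is generic. Its treewidth is $\ell-1$, and Theorems 4.1 and 4.2 apply. ∎

Finally, the exponent of $b$ in Lemma 3.4 must be linear in $k$. A related bound for counting appears in [13].

**Proposition 4.6.** *Let $k,L\ge2$ and $b=L\lceil k\log_2L+2\rceil$. In the oracle model of Section 3.2, computing a $\frac12$-approximation of $\pi$ requires at least $L^{k-1}/(3k)$ calls in the worst case. For fixed $k$, this is $b^{k-1-o(1)}$.*

## 5 Discussion

For probabilities with $O(\log N)$ bits, approximating a UCQ and evaluating its generic supports have the same complexity up to polylogarithmic factors. Any new upper or lower bound for Boolean evaluation thus carries over to approximate PQE. Two questions remain.

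1. The overhead $b^{O(k)}$ is large even for short queries. Proposition 4.6 limits only black-box methods. Can an algorithm that exploits a join tree reach time $\mathrm{poly}(k,b,\log N)\cdot N/\epsilon^2$ for acyclic self-join-free queries?
2. Is there a similar characterization for queries with disequalities or negated atoms, whose supports are not closed under homomorphisms?

## A Probabilistic tools

**Lemma A.1 (Chebyshev).** *Let $Z\ge0$ have mean $m$ and second moment at most $Km^2$. The average of $s$ independent copies differs from $m$ by more than $\eta m$ with probability at most $K/(s\eta^2)$.*

**Lemma A.2 (Median bound, from Hoeffding's inequality).** *Let $d$ be odd. If each of $d$ independent numbers lies in a fixed interval with probability at least $3/4$, then their median lies in it with probability at least $1-e^{-d/8}$.*

## B Missing proof from Section 2

*Proof of Lemma 2.2.* A folding is surjective on elements. It is an isomorphism exactly when the two domains have the same size.

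(1) One direction holds because images of supports are supports. For the other, let $M_0\subseteq W$ be a minimal support. The supports that fold onto $M_0$ include $M_0$ and have bounded domain size. Choose one, $M$, with the largest domain.

If a proper subset of $M$ were a support, its image would be a support properly contained in $M_0$. So $M$ is minimal. If a support $M'$ folds onto $M$, it also folds onto $M_0$. By maximality, the domains of $M'$ and $M$ have equal size, and the folding is an isomorphism. Hence $M$ is generic, and $M\to M_0\subseteq W$ is injective on facts.

(2) Let $M$ be generic. By minimality, $M=\phi(Q_i)$ for some $i$ and some homomorphism $\phi$, so $|M|\le k$. Also by minimality, every endomorphism of $M$ is surjective on facts and hence on elements. It is therefore an automorphism.

Partition the atoms of $Q_i$ by their images under $\phi$. Let $\sim$ be the least equivalence relation on variables that identifies corresponding arguments of atoms in the same class. The quotient $M'=Q_i/{\sim}$ is a support with at most $|M|$ facts, and $\phi$ induces a homomorphism from $M'$ onto $M$. This is a folding, so $M\cong M'$.

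Thus $M$ is determined by $i$ and a partition, which leaves at most $qk^k$ candidates. Minimality and genericity of a candidate can be checked exhaustively, since only finitely many databases, up to isomorphism, fold onto it.

(3) Let $M$ be generic. A homomorphism $Q\to M$ is surjective on facts by minimality, and injective on facts because the symbols are distinct. So it is a folding, and $M\cong Q$. The set $\mathcal G(Q)$ is nonempty by (1). ∎

## C Missing proofs from Section 3

*Proof of Lemma 3.3.* For $x\ne y$, the vector $A_B(x+y)$ is uniform, and $A_Bx+c_B$ is uniform given $A_B$. So the pair $(A_Bx+c_B,\,A_By+c_B)$ is uniform. Different blocks are independent, which proves the first claim.

Each $I_v$ is a union of at most $2b$ dyadic intervals. Membership of $A_Bx+c_B$ in a dyadic interval fixes its leading bits, and lying below $u$ fixes the leading bits of $x$. Thus $v\in U_u$ if and only if one of at most $2b$ linear systems over $\mathbb F_2$ is solvable. Gaussian elimination decides this. ∎

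*Proof of Lemma 3.2.* The algorithm scores only the non-root nodes on the path to $x$ and their siblings. There are $2J$ such nodes, so Lemma 3.3 gives the cost bound.

For the analysis, generate all worlds and scores in advance and condition on them. The algorithm reaches $x$ exactly when it starts at an ancestor of $x$ of height at most $h(x)$. There are $2^{J-j}$ nodes of height $j$, so this has probability
$$\frac1{J+1}\sum_{j=0}^{h(x)}2^{j-J}=\frac{2^{-J}}{\omega(x)}.$$
Removing the conditioning, we obtain
$$\mathbb E[\omega\,g(W)]=2^{-J}\sum_x\mathbb E\,g(W_x)=\mathbb E_\mu g.$$
In the same way, using $\omega(x)\le(J+1)2^{-h(x)}$,
$$\mathbb E[\omega^2f(W)^2]\le(J+1)\,2^{-J}\sum_x\mathbb E\big[2^{-h(x)}f(W_x)^2\big]. \tag{2}$$

Fix a leaf $x$ and condition only on $W_x$, where $a:=f(W_x)>0$. For $j<J$, let $u$ be the ancestor of $x$ at height $j$, and let $u'$ be its sibling. If $h(x)=j$, then the score of $u'$ is at least the score of $u$. If both scores are accurate, this implies
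$$2f(U_{u'})\ge f(U_u)/2\ge a/2,$$
where the second step uses monotonicity.

The set $U_{u'}$ is a union of $2^j$ worlds. By pairwise independence, each has conditional distribution $\mu$. Subadditivity gives $\mathbb E[f(U_{u'})\mid W_x]\le2^jm$. By Markov's inequality and the guarantee of the scorer,
$$\Pr[h(x)=j\mid W_x]\le\frac{4\cdot2^jm}{a}+2\cdot2^{-J}.$$
Multiply by $2^{-j}$, sum over $j<J$, and add $2^{-J}$ for the case $h(x)=J$. This yields
$$\mathbb E[2^{-h(x)}\mid W_x]\le\frac{4Jm}{a}+5\cdot2^{-J}.$$
Now multiply by $a^2$ and average over $W_x$. Worlds with $a=0$ contribute nothing, and $a^2\le a$. Therefore
$$\mathbb E\big[2^{-h(x)}f(W_x)^2\big]\le4Jm^2+5\cdot2^{-J}m\le(4J+5)m^2,$$
where the last step uses that $m=0$ or $m\ge2^{-J}$. Substituting in (2) completes the proof. ∎

*Proof of Lemma 3.5.* We use downward induction on $i$. The case $i=k$ is exact.

Let $i<k$ and $m=f_i(X)$. By induction, Estimate$_{i+1}(X,\cdot)$ is a scorer. By (1) and Lemma 3.2, the quantity $\omega f_{i+1}(X,W)$ of a trial has mean $m$ and second moment at most $Km^2$. By Lemma A.1, its average over $s$ trials lies in $[(1-\eta)m,(1+\eta)m]$ except with probability $K/(s\eta^2)=1/8$.

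The $s$ fresh estimates $z$ all satisfy the induction hypothesis except with probability $s\gamma\le1/8$. So, with probability at least $3/4$, the average of the recorded values $\omega z$ lies in
$$[(1-\eta)^{k-i}m,\ (1+\eta)^{k-i}m].$$
By Lemma A.2, the median leaves this interval with probability at most $e^{-d/8}\le\gamma$. ∎

*Proof of Lemma 3.4.* Condition on the first $i-1$ rounds of Algorithm 3. By (1) and Lemmas 3.2 and 3.5, multiplying by $\omega_i$ turns an expectation over round $i$ into an expectation over $W_i\sim\mu_i$. Applying this for $i=k,\dots,1$ proves the identity. The same lemmas give
$$\mathbb E\big[\omega_i^2f_i(W_1,\dots,W_i)^2\mid\text{earlier rounds}\big]\le Kf_{i-1}(W_1,\dots,W_{i-1})^2.$$
Iterating, and using $f_k^2=F$ and $f_0=\pi$, proves the second moment bound.

A call to Estimate$_i$ with $i<k$ makes at most $ds(2J+1)=O(k^2J^4)$ calls to Estimate$_{i+1}$. The recursion has depth at most $k$, so there are $(2kb)^{O(k)}$ calls in all.

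All arithmetic can be exact. With $\Delta=\prod_{j=0}^J(2^{j+1}-1)$, every estimate and every product of weights is a multiple of $(s\Delta)^{-k}$ and is at most $(J+1)^k$. Such numbers have $\mathrm{poly}(k,b)$ bits. ∎

*Proof of Lemma 3.6.* The first claim uses the standard tagging argument for cores; see [18]. Given sets $X_a\subseteq V_a$, form a database $D'$ as follows. For each $a=R(x_1,\dots,x_r)\in M$ and each fact $R(c_1,\dots,c_r)\in X_a$ with the same symbol, include $R((x_1,c_1),\dots,(x_r,c_r))$. The parts are disjoint, so $|D'|\le N$.

If a homomorphism $\phi$ satisfies $\phi(a)\in X_a$ for all $a$, then $x\mapsto(x,\phi(x))$ maps $M$ to $D'$. Conversely, let $\psi:M\to D'$ be a homomorphism. Its first coordinate $\sigma$ is an endomorphism of the core $M$, and hence an automorphism. Then $\psi\circ\sigma^{-1}$ has the form $x\mapsto(x,\phi(x))$. The first coordinates of the image of $a$ show that this fact came from $X_a$, so $\phi(a)\in X_a$. Thus the oracle answers $1$ exactly when $D'\models M$.

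For the second claim, $F_\tau(W)=1$ gives a homomorphism from a support to $W$, so $W\models Q$. If $W\models Q$, take $M$ and $\phi$ from Lemma 2.2(1). The facts $\phi(a)$ are distinct members of a world, so they lie in distinct blocks. A random test chooses $M$ and gives the block of each $\phi(a)$ the colour $a$ with probability $|\mathcal G(Q)|^{-1}|M|^{-|M|}\ge\rho$. ∎

## D Missing proofs from Section 4

*Proof of Theorem 4.4.* Let $\mathcal C=\bigcup_{Q\in\mathcal Q}\mathcal G(Q)$. By Lemma 2.2, it is a recursively enumerable class of cores of bounded arity.

**Unbounded treewidth.** Grohe's reduction from Clique produces instances $(M,D)$ in which $M\in\mathcal C$ is computed from the clique size alone. Enumerate $\mathcal Q$ until a query $Q$ with $M\in\mathcal G(Q)$ appears. The time for this and the size of $Q$ are computable functions of the clique size. By Theorem 4.1, an FPTRAS would then give a randomized fixed-parameter algorithm for Clique.

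**Bounded treewidth.** We follow the proof of Theorem 3.1. The oracles $F_\tau$ now take polynomial time. To allow arbitrary rational probabilities, we replace Lemma 3.4 by a sampler based on Theorem 4.3 and self-reducibility [19].

Fix $\tau=(M,\chi)$. Give each $a\in M$ its own relation symbol. Keep only the facts of $V_a$ that have the original symbol of $a$, and rename them accordingly. Then $F_\tau$ is a self-join-free query of bounded treewidth, and hence of bounded hypertree width.

Order the facts $v_1,\dots,v_N$. For $\sigma\in\{0,1\}^i$, let $\pi(\sigma)$ be the probability of $F_\tau$ when the first $i$ facts are fixed according to $\sigma$. Theorem 4.3 gives estimates $\tilde\pi(\sigma)$ of relative error $\theta=1/(4N)$ in polynomial time. For the analysis, draw these estimates independently in advance, each conditioned on being accurate.

If the estimate for the empty string is zero, then $\pi_\tau=0$ and we set $Y=0$. Otherwise build $W$ one fact at a time. Given $\sigma\in\{0,1\}^i$, put $p_1=p(v_{i+1})$ and $p_0=1-p_1$. Append the bit $c$ with probability $\lambda_c$ proportional to $p_c\tilde\pi(\sigma c)$. This keeps $\pi(\sigma)>0$, so at the end $F_\tau(W)=1$. Let $\omega$ be the product of the ratios $p_c/\lambda_c$ along the way.

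Every accepted world of positive probability can be produced, and $\omega$ is the ratio of its probability under $\mu$ to its sampling probability. Thus
$$\mathbb E[\omega F_\tau(W)g(W)]=\mathbb E_\mu[F_\tau g]\quad\text{for every }g.$$
Moreover,
$$\frac{p_c}{\lambda_c}\le\frac{1+\theta}{1-\theta}\cdot\frac{\pi(\sigma)}{\pi(\sigma c)}.$$
The product telescopes to $\omega\le(1-2\theta)^{-N}\pi_\tau\le2\pi_\tau$.

These are the only properties of the sampler that the proof of Theorem 3.1 needs, with $4$ in place of $K^k$. So $O(\rho^{-2}\epsilon^{-2})$ samples suffice, and they use $O(N\rho^{-2}\epsilon^{-2})$ estimates. Taking medians makes all these estimates accurate except with probability $1/10$. The actual algorithm can therefore be coupled with the analysed one except with that probability, and its total failure probability is at most $3/10$. ∎

*Proof of Proposition 4.6.* Let $\beta=\lceil k\log_2L+2\rceil$. Each part is a copy of $\{1,\dots,L\}$, in which $j$ is present independently with probability $2^{-\beta j}$. There is a value $t$ such that the set $S$ of tuples with coordinate sum $t$ has at least $L^{k-1}/k$ members.

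Let $H_0$ consist of all tuples with sum greater than $t$. For $e\in S$, let $H_e=H_0\cup\{e\}$. The value of $\pi$ is at most $L^k2^{-\beta(t+1)}\le2^{-\beta t}/4$ for $H_0$, and at least $2^{-\beta t}$ for $H_e$. A $\frac12$-approximation must therefore distinguish them.

A call $(X_1,\dots,X_k)$ is answered differently for $H_0$ and $H_e$ only if its box contains $e$ and no tuple of larger sum. This forces $e=(\max X_1,\dots,\max X_k)$, so each call exposes at most one $e$. On $H_0$, the algorithm must expose each $e\in S$ with probability at least $1/3$. Summing over $S$ shows that it makes at least $|S|/3$ calls in expectation. ∎
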